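\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Oa}{\mathcal{O}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\db}{\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Level-set inverse estimates and the Lieb--Solovej conjecture]
{Level-set inverse estimates and the Lieb--Solovej conjecture on Grassmannians
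and on the other classical compact Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the conjecture of Lieb and Solovej that, in an irreducible
representation of a compact Lie group, coherent states maximize the integral of
every convex function of the Husimi density. We prove a sharp inverse estimate
of Markov--Bernstein type, valid on each level set of the density separately.
From it we deduce the conjecture, with its cases of equality, whenever the
coherent states form a classical Hermitian symmetric space. This covers all
representations of $SU(n)$ with rectangular Young diagrams, in particular Slater
determinants, as well as fermionic Gaussian states. For arbitrary highest
weights, we obtain the conjectured inequality for the convex functions in the
range of one explicit averaging operator.
\end{abstract}

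\maketitle

\section{Introduction}

Coherent states assign to each quantum state a density on a classical phase
space. How strongly this density can concentrate is a basic question in quantum
mechanics, in time-frequency analysis and in the theory of spaces of holomorphic
functions. The expected answer is that the coherent states themselves are the
most concentrated, whichever convex functional is used for the comparison.

Specifically, let $V$ be an irreducible unitary representation of a compact
connected semisimple Lie group $G$, with highest weight $\lambda\neq0$ and unit
highest weight vector $v_\lambda$. Let $M$ be the orbit of $v_\lambda$ in the
projective space of $V$, and let $\nu$ be its invariant probability measure. For
a unit vector $f\in V$, the Husimi density is $u_f(x)=|\ip{x}{f}|^2$, where
points of $M$ are represented by unit vectors $x$. Writing $u_0=u_{v_\lambda}$,
we ask whether
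\begin{equation}\label{LS}
  \int_M\Phi(u_f)\dd\nu\le\int_M\Phi(u_0)\dd\nu
  \qquad\text{for all convex }\Phi\in C([0,1]).
\end{equation}
The choice $\Phi(t)=t\log t$ gives the Wehrl entropy, and $\Phi(t)=t^r$ gives
sharp Nikolskii-type inequalities. The choice $\Phi(t)=(t-\tau)_+$ determines
how much of $u_f$ a set of given measure can carry.

The problem originates with Wehrl \cite{Wehrl}, whose entropy conjecture for the
Heisenberg group was proved by Lieb \cite{Lieb}; the cases of equality are due to
Carlen \cite{Carlen}. Lieb conjectured the analogous statement for $SU(2)$. After
partial results by Schupp \cite{Schupp} and Bodmann \cite{Bodmann}, Lieb and
Solovej proved \eqref{LS} for $SU(2)$ in \cite{LS14}, and for the symmetric
representations of $SU(n)$, where $M$ is a projective space, in \cite{LS16}. They
conjectured that \eqref{LS} is a general property of highest weight vectors.
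Equality and stability on projective spaces were studied by Nicola, Riccardi andTilli \cite{NRT}. A second approach, developed by Nicola and Tilli \cite{NT},
Kulikov \cite{Kulikov}, Frank \cite{Frank} and Kulikov et al.\ \cite{KNOT},
requires the superlevel sets of $u_0$ to solve an isoperimetric problem. It has
been applied mainly in constant curvature.

For other highest weights, the results known to us concern special functions
$\Phi$. Sugita \cite{Sugita} treated integer powers for general compact groups.
We also recall a preprint from 2026, which we attribute to H.~Zhang \cite{Zhang}
but have not been able to consult. As we remember it, it settles the entropy, the
powers $t^r$ with $r>1$, and a restricted class of convex functions, for all
compact semisimple groups. Its method is a second variation along the generators
of the group, combined with Kostant's quadratic identity, in the spirit of Frank
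and Lieb \cite{FL}. We use this computation in Lemma \ref{le_second}, and claim
no novelty for it or for the entropy and power cases. Inequalities for all powers
do not imply \eqref{LS}. To our knowledge, \eqref{LS} has remained open for
simple groups whenever $M$ is not a projective space, including the case of
Slater determinants.\footnote{The literature on coherent states is cited from
memory, and our account of recent preprints may be incomplete.}

The second variation contains a first order term without a sign, weighted by the
non-polynomial function $u_f\Phi''(u_f)$. Georgoulis and Paraschis \cite{GP} meet
a term of this kind in the analysis of discontinuous Galerkin methods for the
$p$-Laplacian. Their idea is that Markov's inequality controls the \emph{level
sets} of a polynomial \cite[Lemma 4.1]{GP}. Inverse estimates therefore survive
when the polynomial is raised to an arbitrary positive power, and extend to
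non-polynomial weights, so that the term without a sign can be absorbed
\cite[Lemmas 4.2, 4.4 and 5.1]{GP}. Our argument has a similar structure. In our problem,
however, no constant may be lost and the weight is arbitrary, so that the
estimate needs a different proof.

The first part of this work establishes the inverse estimate
\begin{equation*}
  \Big|\int_M\eta(u_f)\,D_Xu_f\dd\nu\Big|\le|\lambda|\,|X|\int_M\eta(u_f)\,u_f\dd\nu
  \qquad\text{for all continuous }\eta\ge0,
\end{equation*}
on the classical Hermitian symmetric spaces, namely the Grassmannians, the
Lagrangian Grassmannians, the varieties of pure spinors and the quadrics. Here,
$D_Xu_f$ is the derivative along a Hermitian generator $X$, and the constant is
the same as for $\eta\equiv1$. From this we deduce \eqref{LS} on all these
spaces (Theorem \ref{th_main}). We also obtain a sharp concentration inequality
and a sharp counterpart of the level-set lemma of \cite{GP}.

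The second part concerns arbitrary highest weights. There we can prove the
inverse estimate only after averaging over the levels. We obtain \eqref{LS} for
the correspondingly averaged convex functions (Theorem \ref{th_general}), which
falls short of the conjecture in its full generality.

Section \ref{sec_pre} collects notation and classical tools. The inverse estimate
is proved in Section \ref{sec_inv}, and is applied to \eqref{LS} in Section
\ref{sec_main}. Section \ref{sec_ext} contains the extension to arbitrary highest
weights, and Section \ref{sec_ex} gives two explicit examples.

\section{Preliminaries}\label{sec_pre}

\subsection{Notation and coherent states}
We may take $G$ to be simply connected. Let $\mathfrak g$ be its Lie algebra and
let $\pp=i\mathfrak g$, whose elements act on $V$ as traceless Hermitian
operators. We fix an invariant inner product $(\cdot,\cdot)$ on $\pp$, with norm
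$|\cdot|$ and orthonormal basis $\{X_\ell\}$. Weights are identified with
elements of a maximal abelian subspace $\mathfrak a\subset\pp$. Hermitian inner
products are linear in the first argument.

The set $\Oa$ of \emph{coherent vectors} consists of the unimodular multiples of
the vectors in $Gv_\lambda$. Functions on $\Oa$ that do not depend on the phase
are regarded as functions on $M$. For $f\in V$, $X\in\pp$ and $x\in\Oa$, we set
\begin{equation*}
  u_f(x)=|\ip{x}{f}|^2,\qquad
  D_Xu_f(x)=\re\big(\ip{Xx}{f}\,\overline{\ip{x}{f}}\big)
  =\frac12\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}u_{e^{tX}f}(x).
\end{equation*}
For a unit vector $f$, let $\mu(f)=\sum_\ell\ip{X_\ell f}{f}X_\ell\in\pp$. The map
$\mu$ is equivariant, and $\mu(v_\lambda)=\lambda$. On $M$, we write
$m_X(x)=\ip{Xx}{x}=(\mu(x),X)$. By Schur's lemma,
\begin{equation}\label{schur}
  \int_Mu_f\dd\nu=\frac{|f|^2}{\dim V},\qquad\int_Mm_X\dd\nu=0.
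\end{equation}

The orbit $M$ is a compact connected complex manifold, homogeneous under the
complexified group $G_\C$. For a local holomorphic lift $x(z)\in V\setminus\{0\}$,
its K\"ahler metric is $g_{j\bar k}=\partial_j\db_k\log|x(z)|^2$, and $\nu$ is the
normalized volume. We put
\[
  \Delta=\sum_{j,k} g^{j\bar k}\partial_j\db_k,\qquad
  \Ric_{j\bar k}=-\partial_j\db_k\log\det g.
\]
The Ricci form is positive \cite[Chapter 8]{Besse}, and we denote by $\kappa_0>0$
the largest constant with $\Ric\ge\kappa_0g$. Pointwise formulas are written in
coordinates with $g_{j\bar k}=\delta_{jk}$ at the point in question. Thus, for
smooth real functions $a,b$, we have
$\ip{\partial a}{\partial b}=\sum_j\partial_ja\,\db_jb$ and
\begin{equation}\label{ibp}
  \int_M\re\ip{\partial a}{\partial b}\dd\nu=-\int_Ma\,\Delta b\dd\nu.
\end{equation}

\subsection{Algebraic and differential identities}
The next two lemmas are classical. The first goes back to Delbourgo and Fox
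\cite{DF} and to Kostant (see \cite{Licht}).

\begin{lemma}\label{le_alg}
The eigenvalues of $X\in\pp$ on $V$ are at most $|\lambda||X|$. A unit vector $f$
with $|\mu(f)|=|\lambda|$ is coherent. Moreover,
\begin{equation}\label{kostant}
  \sum_\ell\ip{X_\ell x}{f}^2=|\lambda|^2\ip{x}{f}^2
  \qquad\forall x\in\Oa,\ f\in V.
\end{equation}
\end{lemma}
\begin{proof}
Each element of $\pp$ is conjugate to an element of $\mathfrak a$, and each weight
$\xi$ satisfies $|\xi|\le|\lambda|$. This gives the first assertion.

For the second, we may assume $\mu=\mu(f)\in\mathfrak a$. Decomposing $f$ into
weight vectors, we have $|\lambda|^2=\ip{\mu f}{f}=\sum_\xi(\xi,\mu)|f_\xi|^2$.
Hence $f$ is a weight vector of weight $\mu$. A weight of length $|\lambda|$ is a
Weyl conjugate of $\lambda$, so that $f\in\Oa$.

Finally, $\sum_\ell X_\ell\otimes X_\ell$ commutes with $G$. It is the sum of its
Cartan part and of terms $E_\alpha\otimes E_{-\alpha}$, with $E_\alpha$ root
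vectors. The latter terms annihilate $v_\lambda\otimes v_\lambda$, and the Cartan
part multiplies it by $|\lambda|^2$. Thus,
$\sum_\ell X_\ell x\otimes X_\ell x=|\lambda|^2x\otimes x$ on $\Oa$, and we pair
this identity with $f\otimes f$.
\end{proof}

\begin{lemma}\label{le_diff}
Let $u=u_f$ and $X\in\pp$. Then,
\begin{align}
  \partial_j\db_k\log u&=-g_{j\bar k}\quad\text{on }\{u>0\},\label{loghol}\\
  D_Xu&=m_Xu+\re\ip{\partial u}{\partial m_X}.\label{DX}
\end{align}
If $\Ric=\kappa_0g$, then also $\Delta m_X=-\kappa_0m_X$.
\end{lemma}
\begin{proof}
The first identity follows from $u=|\ip{x(z)}{f}|^2/|x(z)|^2$.

For the second, choose the lift so that $x$ and the $\partial_jx$ are orthonormal
at the given point. There, $\db_jm_X=\ip{Xx}{\partial_jx}$ and
$\partial_ju=\ip{\partial_jx}{f}\overline{\ip{x}{f}}$. Since $Xx$ is tangent to
the cone over $M$, we have
\[
  Xx=m_Xx+\sum_j(\db_jm_X)\,\partial_jx,
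\]
which gives \eqref{DX}.

The last display also shows that $Z^j=\sum_kg^{j\bar k}\db_km_X$ is the
holomorphic vector field induced by $X$. Its divergence is
$\Delta m_X=\sum_j(\partial_jZ^j+Z^j\partial_j\log\det g)$. Hence, if
$\Ric=\kappa_0g$,
\[
  \db_k\Delta m_X=-\sum_jZ^j\Ric_{j\bar k}=-\kappa_0\db_km_X.
\]
So $\Delta m_X+\kappa_0m_X$ is constant, and the constant vanishes by
\eqref{schur}.
\end{proof}

\subsection{An $L^2$-estimate}
Let $V'$ be a finite-dimensional Hilbert space, let $S$ be a holomorphic subbundle
of $M\times V'$, and let $P(x)$ be the orthogonal projection onto $S_x$. For a
smooth real function $\psi$ and a tuple $\tau=(\tau_j)$ of vectors in $S_x$, define
\begin{equation}\label{nakano}
  \Ra(\tau)=\sum_{j,k}\big(\Ric_{j\bar k}+\partial_j\db_k\psi\big)\ip{\tau_j}{\tau_k}
  -\Big|\sum_j(\partial_jP)\tau_j\Big|^2.
\end{equation}
By the curvature formula for subbundles \cite[Chapter V, \S14]{Demailly}, this is
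the Nakano curvature form of $S\otimes K_M^{-1}$, when the metric of $S$ is
multiplied by $e^{-\psi}$. We need the following form of H\"ormander's estimate;
see \cite[Chapters VII and VIII]{Demailly}.

\begin{lemma}\label{le_hor}
Assume $\Ra\ge0$. Let $s$ be a smooth section of $S$, orthogonal in
$L^2(e^{-\psi}\nu)$ to all holomorphic sections. If $A\ge0$ is continuous and
$|\sum_j\ip{\db_js}{\tau_j}|^2\le A\,\Ra(\tau)$, at all points and for all $\tau$,
then
\[
  \int_M|s|^2e^{-\psi}\dd\nu\le\int_MA\,e^{-\psi}\dd\nu.
\]
\end{lemma}
\begin{proof}
Norms and adjoints are taken in $L^2(e^{-\psi}\nu)$. By Hodge theory,
$s=\db^*\tau$ for a smooth $S$-valued $(0,1)$-form $\tau$ with $\db\tau=0$. The
Bochner--Kodaira--Nakano inequality gives
$\int\Ra(\tau)e^{-\psi}\dd\nu\le\|s\|^2$. Therefore,
\[
  \|s\|^2=\int_M\sum_j\ip{\db_js}{\tau_j}\,e^{-\psi}\dd\nu
  \le\Big(\int_M Ae^{-\psi}\dd\nu\Big)^{1/2}\|s\|.\qedhere
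\]
\end{proof}

Our weights are built from the following cut-off. Given $c\in\R$ and
$\varepsilon>0$, we fix a smooth convex function $\theta$ on $\R$ with
\begin{equation}\label{theta}
  \theta=0\ \text{ on }(-\infty,c],\qquad
  \theta'=1\ \text{ on }[c+\varepsilon,\infty).
\end{equation}
Then, $0\le\theta'\le1$. The function $\theta(\log u_f)$ is smooth on $M$, since
it vanishes near the zeros of $u_f$.

\section{Inverse estimates on level sets}\label{sec_inv}

\subsection{Classical Hermitian symmetric spaces}
The proof uses only the following properties of the representation.

\begin{assumption}\label{ass}
The Lie algebra $\mathfrak g$ is simple, $\Ric=\kappa_0g$, and there is an
irreducible unitary representation $(\pi',V')$ of $G$ in which $\pi'(\lambda)$ has
exactly two distinct eigenvalues $a_+>a_-$.
\end{assumption}

\begin{lemma}\label{le_list}
Assumption \ref{ass} holds in the following cases, for every integer $N\ge1$.
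Here, $\varpi_k$ denotes the $k$-th fundamental weight.
\begin{center}\upshape
\begin{tabular}{llll}
\toprule
$G$ & $\lambda$ & $M$ & $V'$\\
\midrule
$SU(n)$ & $N\varpi_k$, $1\le k<n$ & Grassmannian & $\C^n$\\
$Sp(n)$ & $N\varpi_n$ & Lagrangian Grassmannian & $\C^{2n}$\\
$Spin(2n)$, $n\ge3$ & $N\varpi_{n-1}$, $N\varpi_n$ & pure spinors & $\C^{2n}$\\
$Spin(n)$, $n\ge5$ & $N\varpi_1$ & quadric & (half-)spin\\
\bottomrule
\end{tabular}
\end{center}
\end{lemma}
\begin{proof}
These orbits are the classical irreducible compact Hermitian symmetric spaces.
Their isotropy representations are irreducible, so that the invariant form $\Ric$
is a multiple of $g$.

In standard coordinates, $\lambda$ is proportional, respectively, to
$(1,\dots,1,0,\dots,0)$ modulo the trace, to $(1,\dots,1)$, to
$(1,\dots,1,\pm1)$, and to $(1,0,\dots,0)$. The weights of $V'$ are $e_j$ in the
first case, $\pm e_j$ in the next two, and of the form
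$(\pm\frac12,\dots,\pm\frac12)$ in the last. In each case, their inner products
with $\lambda$ take exactly two values.
\end{proof}

Under Assumption \ref{ass}, we have $a_+>0>a_-$, since $\pi'(\lambda)$ is
traceless. As $\mu(x)$ is conjugate to $\lambda$ for $x\in M$, the operator
\begin{equation}\label{P}
  P(x)=\frac{\pi'(\mu(x))-a_-I}{a_+-a_-}
\end{equation}
is an orthogonal projection. We denote its range by $S_x$, and we set
\begin{equation*}
  \beta=\frac{-a_-}{a_+-a_-}\in(0,1),\qquad\kappa=\kappa_0(1-\beta)>0.
\end{equation*}

\begin{lemma}\label{le_bundle}
The spaces $S_x$ form a holomorphic subbundle $S$ of $M\times V'$, whose only
holomorphic section is zero. Moreover,
\begin{equation}\label{Pid}
  \Delta P=-\kappa_0(P-\beta I),\qquad
  \sum_j(\partial_jP)(\db_jP)=\kappa_0\beta\,(I-P).
\end{equation}
\end{lemma}
\begin{proof}
The stabilizer of the line $\C v_\lambda$ in $G_\C$ is a connected parabolic
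subgroup. Its Lie algebra is spanned by $\mathfrak a$ and by the root vectors
$E_\alpha$ with $(\alpha,\lambda)\ge0$. These preserve the top eigenspace of
$\pi'(\lambda)$. Hence, $S$ is homogeneous under $G_\C$, and is therefore
holomorphic.

A holomorphic section of $S$ is a holomorphic map $M\to V'$, and so it is a
constant in $\bigcap_xS_x$. This intersection is a proper invariant subspace of
$V'$, and thus it is zero.

The first identity in \eqref{Pid} follows from \eqref{P} and Lemma \ref{le_diff}.
For the second, we apply $\db_j$ to $Ps=s$, with $s$ a local holomorphic section,
and find $(\db_jP)P=0$. Together with the derivative of $P^2=P$, this gives
\[
  \db_jP=P(\db_jP)(I-P),\qquad\partial_jP=(\db_jP)^*=(I-P)(\partial_jP)P.
\]
Applying $\Delta$ to $P^2=P$, we obtain
\[
  \Delta P=P\,\Delta P+(\Delta P)P
  +\sum_j\big((\partial_jP)(\db_jP)+(\db_jP)(\partial_jP)\big).
\]
Multiplication by $I-P$ on both sides yields the second identity.
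\end{proof}

\subsection{Inverse estimates}
We can now prove the estimate on which the main theorem rests.

\begin{lemma}\label{le_inv}
Let Assumption \ref{ass} hold. Then, for all $f\in V$, $X\in\pp$ and continuous
$\eta:[0,\infty)\to[0,\infty)$, we have
\begin{equation}\label{inv}
  \Big|\int_M\eta(u_f)\,D_Xu_f\dd\nu\Big|
  \le|\lambda|\,|X|\int_M\eta(u_f)\,u_f\dd\nu.
\end{equation}
\end{lemma}
\begin{proof}
Write $u=u_f$ and $w=\log u$. Fix a unit vector $e\in V'$, and let
\[
  \phi=Pe,\qquad H=|\phi|^2=\ip{Pe}{e},\qquad
  Y=\sum_\ell\ip{\pi'(X_\ell)e}{e}X_\ell.
\]
Then, $\phi$ is a smooth section of $S$, and $H=(m_Y-a_-)/(a_+-a_-)$. From
\eqref{Pid}, we have $|\db\phi|^2:=\sum_j|\db_j\phi|^2=\kappa_0\beta(1-H)$ and,
thus,
\begin{equation}\label{DeltaH}
  \Delta H=-\kappa_0(H-\beta)=|\db\phi|^2-\kappa H.
\end{equation}

\emph{Step 1: curvature.} We take $\psi=\kappa\theta(w)$, with $\theta$ as in
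\eqref{theta}. Below, $\theta$ and its derivatives are evaluated at $w$. By
\eqref{loghol},
\[
  \partial_j\db_k\psi=\kappa\theta''\,\partial_jw\,\db_kw-\kappa\theta'g_{j\bar k}.
\]
By \eqref{Pid}, the map $\tau\mapsto\sum_j(\partial_jP)\tau_j$ has squared norm
$\kappa_0\beta$. Since $\Ric=\kappa_0g$, the form \eqref{nakano} satisfies
\begin{equation}\label{curv}
  \Ra(\tau)\ge\kappa\Big((1-\theta')|\tau|^2
  +\theta''\Big|\sum_j(\partial_jw)\tau_j\Big|^2\Big)\ge0.
\end{equation}

\emph{Step 2: the $L^2$-estimate.} Let $s=(1-\theta')\phi$, so that
$\db_js=(1-\theta')\db_j\phi-\theta''(\db_jw)\phi$. Then,
\[
  \Big|\sum_j\ip{\db_js}{\tau_j}\Big|
  \le(1-\theta')|\db\phi|\,|\tau|+\theta''|\phi|\,\Big|\sum_j(\partial_jw)\tau_j\Big|.
\]
By \eqref{curv} and the Cauchy--Schwarz inequality, the pointwise hypothesis of
Lemma \ref{le_hor} holds with
$A=\kappa^{-1}\big((1-\theta')|\db\phi|^2+\theta''H\big)$. The orthogonality
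hypothesis is void, by Lemma \ref{le_bundle}. Therefore,
\begin{equation}\label{afterhor}
  \kappa\int_M(1-\theta')^2H\,e^{-\kappa\theta}\dd\nu
  \le\int_M\big((1-\theta')|\db\phi|^2+\theta''H\big)e^{-\kappa\theta}\dd\nu.
\end{equation}

\emph{Step 3: localization to one level.} Define functions on $\R$ by
\[
  \chi=(1-\theta')e^{-\kappa\theta},\qquad
  h=-\chi'=\big(\theta''+\kappa\theta'(1-\theta')\big)e^{-\kappa\theta}.
\]
Then, $h\ge0$ is supported in $[c,c+\varepsilon]$ and has integral one. Since
\[
  \kappa(1-\theta')^2e^{-\kappa\theta}
  =\kappa\chi-\kappa\theta'(1-\theta')e^{-\kappa\theta},
\]
inequality \eqref{afterhor} and identity \eqref{DeltaH} give
\[
  0\le\int_M\big(h(w)H+\chi(w)\Delta H\big)\dd\nu
  =\int_Mh(w)\big(H+\re\ip{\partial w}{\partial H}\big)\dd\nu,
\]
where \eqref{ibp} was used in the last step. In view of \eqref{DX}, this states
that
\begin{equation}\label{onelevel}
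  \int_Mh(\log u)\,\frac{D_Yu-a_-u}{u}\dd\nu\ge0.
\end{equation}

Translating $\theta$ shows that \eqref{onelevel} holds for every translate of $h$.
Hence, it holds for $k*h$ in place of $h$, whenever $k\in C_c(\R)$ is
nonnegative. Taking $c=0$ and $\varepsilon\to0$, we obtain it for $k$ itself,
because the quotient in \eqref{onelevel} is bounded where $u$ is bounded away
from zero. With $k(\log t)=t\eta(t)$, this gives
\begin{equation}\label{lower}
  \int_M\eta(u)\,D_Yu\dd\nu\ge a_-\int_M\eta(u)\,u\dd\nu
\end{equation}
for all nonnegative $\eta\in C_c((0,\infty))$. Since $D_Yu$ vanishes wherever $u$
does, dominated convergence extends \eqref{lower} to all continuous $\eta\ge0$.

\emph{Step 4: the constant.} If $\int\eta(u)u\dd\nu=0$, then $\eta(u)D_Xu\equiv0$,
and \eqref{inv} is trivial. Otherwise, define $b\in\pp$ by
\[
  (b,X)=\int_M\eta(u)\,D_Xu\dd\nu\Big/\int_M\eta(u)\,u\dd\nu\qquad\forall X\in\pp.
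\]
We have $(b,Y)=\ip{\pi'(b)e}{e}$, and $e$ is arbitrary. So \eqref{lower} says that
$\pi'(b)\ge a_-I$. The dual of $\pi'$ also satisfies Assumption \ref{ass}, with
eigenvalues $-a_->-a_+$, and the same argument gives $\pi'(b)\le a_+I$.
Consequently,
\[
  \tr\big((\pi'(b)-a_+I)(\pi'(b)-a_-I)\big)\le0,
\]
whereas equality holds with $\lambda$ in place of $b$. Both $\pi'(b)$ and
$\pi'(\lambda)$ are traceless, so that
\[
  \tr\pi'(b)^2\le-a_+a_-\dim V'=\tr\pi'(\lambda)^2.
\]
As $\mathfrak g$ is simple, $\tr\pi'(X)^2$ is a positive multiple of $|X|^2$. We
conclude that $|b|\le|\lambda|$, which is \eqref{inv}.
\end{proof}

\begin{remark}\label{rem_inv}
We add three observations on Lemma \ref{le_inv}.
\begin{enumerate}
\item The constant is attained for every $\eta$, by $f=v_\lambda$ and $X=\lambda$.
The corresponding pointwise bound is false in general, since $D_Xu_f/u_f$ is
typically unbounded near the zeros of $u_f$.
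\item Estimate \eqref{inv} passes to outer tensor products of the representations
in Lemma \ref{le_list}. Indeed, we write $X=\sum_iX^{(i)}$ and apply the lemma in
the $i$-th factor, with the other variables fixed. We then use
$\sum_i|\lambda^{(i)}||X^{(i)}|\le|\lambda||X|$.
\item For projective spaces, \eqref{lower} is a complex analogue of an inequality
of Fefferman, Jodeit and Perlman \cite{FJP} on the spherical measure of symmetric
convex sets. The use of H\"ormander's estimate as a substitute for convexity is
due to Berndtsson \cite{Bern98}; see also Cordero-Erausquin \cite{CE}.
\end{enumerate}
\end{remark}

Integrating \eqref{inv} along a flow gives a sharp analogue of
\cite[Lemma 4.1]{GP}, which bounds from below the set where a polynomial stays
comparable to its maximum.

\begin{corollary}\label{cor_plateau}
Let Assumption \ref{ass} hold, and let $f\neq0$. Then,
\[
  \nu\big(\{u_f>\tau\max_Mu_f\}\big)\ge\nu\big(\{u_0>\tau\}\big)
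  \qquad\forall\tau\in(0,1).
\]
\end{corollary}
\begin{proof}
After applying an element of $G$ and rescaling, we may assume that
$\max u_f=u_f(v_\lambda)=1$. Let $X=\lambda$ and $f_t=e^{t(X-|\lambda|^2I)}f$. For
smooth nondecreasing $\Theta$, estimate \eqref{inv} gives
\[
  \frac{\mathrm d}{\mathrm dt}\int_M\Theta(u_{f_t})\dd\nu
  =2\int_M\Theta'(u_{f_t})\big(D_Xu_{f_t}-|\lambda|^2u_{f_t}\big)\dd\nu\le0.
\]
Every weight $\xi\ne\lambda$ has $(\xi,\lambda)<|\lambda|^2$. Hence,
$f_t\to\ip{f}{v_\lambda}v_\lambda$ as $t\to\infty$, and so
$\int\Theta(u_f)\dd\nu\ge\int\Theta(u_0)\dd\nu$. It remains to let $\Theta$
increase to the indicator function of $(\tau,\infty)$.
\end{proof}

\section{Second variation and the sharp inequality}\label{sec_main}

The next lemma holds for all $G$ and $\lambda$. It contains the second variation
computation credited in the introduction.

\begin{lemma}\label{le_second}
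Let $\Phi$ be a polynomial with $\Phi''>0$ on $[0,1]$, and let
$\eta(t)=t\Phi''(t)$. Suppose that
\begin{equation}\label{hyp}
  \int_M\eta(u_f)\,D_Xu_f\dd\nu\le|\lambda|\,|X|\int_M\eta(u_f)\,u_f\dd\nu
\end{equation}
for all unit vectors $f$ and all $X\in\pp$. Then, the inequality in \eqref{LS}
holds for this $\Phi$.
\end{lemma}
\begin{proof}
The functional $\Fa(f)=\int\Phi(u_f)\dd\nu$ attains its maximum on the unit sphere
of $V$. Let $f$ be a maximizer, and write $u=u_f$ and $\mu=\mu(f)$. Since $\Fa$ is
constant on $\Oa$, it suffices to show that $f\in\Oa$.

Fix $\ell$, let $B=X_\ell-\ip{X_\ell f}{f}I$ and $\sigma=|Bf|$, and set
$F_k(x)=\ip{x}{B^kf}$ for $k=0,1,2$. We compare the two curves
\[
  f_t=\frac{e^{tB}f}{|e^{tB}f|},\qquad\tilde f_t=e^{itB}f.
\]
Since $|e^{tB}f|^2=1+2\sigma^2t^2+O(t^3)$, their densities satisfy
\begin{align*}
  u_{f_t}&=u+2t\re(\bar F_0F_1)
    +t^2\big(|F_1|^2+\re(\bar F_0F_2)-2\sigma^2u\big)+O(t^3),\\
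  u_{\tilde f_t}&=u+2t\im(\bar F_0F_1)
    +t^2\big(|F_1|^2-\re(\bar F_0F_2)\big)+O(t^3).
\end{align*}
The function $t\mapsto\Fa(f_t)$ has a maximum at $t=0$. The function
$t\mapsto\Fa(\tilde f_t)$ is constant, by the invariance of $\nu$. Subtracting
their second derivatives at $t=0$, we find
\[
  \int_M\Phi''(u)\re\big((\bar F_0F_1)^2\big)\dd\nu
  +\int_M\Phi'(u)\re\big(\bar F_0(F_2-\sigma^2F_0)\big)\dd\nu\le0.
\]
The second integral is half the derivative of $\Fa$ at $f$ in the direction
$B^2f-\sigma^2f$. This direction is orthogonal to $f$, and so the integral
vanishes.

We now sum over $\ell$. Since $F_1=\ip{X_\ell x}{f}-(\mu,X_\ell)F_0$, identity
\eqref{kostant} shows that
\[
  \sum_\ell\re\big((\bar F_0F_1)^2\big)=(|\lambda|^2+|\mu|^2)u^2-2u\,D_\mu u.
\]
Using \eqref{hyp} with $X=\mu$, we arrive at
\[
  (|\lambda|^2+|\mu|^2)\int_M\eta(u)\,u\dd\nu
  \le2\int_M\eta(u)\,D_\mu u\dd\nu
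  \le2|\lambda||\mu|\int_M\eta(u)\,u\dd\nu.
\]
As $\int\eta(u)u\dd\nu>0$, this forces $|\mu|=|\lambda|$. By Lemma \ref{le_alg},
$f$ is coherent.
\end{proof}

We state the main result for density matrices, that is, for operators
$\varrho\ge0$ on $V$ with $\tr\varrho=1$. We write $u_\varrho(x)=\ip{\varrho x}{x}$.

\begin{theorem}\label{th_main}
Let $(G,\lambda)$ be one of the pairs in Lemma \ref{le_list}, or a product of such
pairs. Then, for every density matrix $\varrho$ and every convex
$\Phi\in C([0,1])$,
\begin{equation}\label{main}
  \int_M\Phi(u_\varrho)\dd\nu\le\int_M\Phi(u_0)\dd\nu.
\end{equation}
If $\Phi$ is strictly convex, equality holds if and only if $\varrho$ is the
projection onto a coherent vector.
\end{theorem}
\begin{proof}
For pure states and polynomials with $\Phi''>0$, the result follows from Lemmas
\ref{le_inv} and \ref{le_second} and Remark \ref{rem_inv}(2). Every convex
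$\Phi\in C([0,1])$ is a uniform limit of such polynomials: take its Bernstein
polynomials and add a small multiple of $t^2$. Mixed states are covered by the
spectral decomposition of $\varrho$ and the convexity of $\Phi$. This proves
\eqref{main}.

Coherent projections clearly give equality. Conversely, let $\Phi$ be strictly
convex and suppose that equality holds. The continuous function
\[
  \delta(\tau)=\int_M\big((u_0-\tau)_+-(u_\varrho-\tau)_+\big)\dd\nu
\]
is nonnegative, by \eqref{main}. Let $J\subset(0,1)$ be a compact interval, and
regard $\Phi''$ as a measure. The function
$t\mapsto\Phi(t)-\int_J(t-\tau)_+\,\Phi''(\mathrm d\tau)$ is convex. Applying
\eqref{main} to it gives $\int_J\delta(\tau)\,\Phi''(\mathrm d\tau)\le0$. Since
$\Phi''$ charges every open interval, $\delta$ vanishes on $(0,1)$.

Now, $\int(u_0-\tau)_+\dd\nu>0$ for all $\tau<1$, and so $\max u_\varrho=1$. Thus,
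$\ip{\varrho x}{x}=1$ for some $x\in\Oa$, and $\varrho$ is the projection onto $x$.
\end{proof}

The functions $(t-\tau)_+$ yield a concentration inequality of Faber--Krahn type.

\begin{corollary}\label{cor_FK}
In the setting of Theorem \ref{th_main}, let $E\subset M$ be measurable with
$0<\nu(E)<1$, and let $E^*=\{u_0>\tau\}$ have the same measure. Then,
\[
  \int_Eu_\varrho\dd\nu\le\int_{E^*}u_0\dd\nu.
\]
\end{corollary}
\begin{proof}
Such a $\tau$ exists, because $u_0$ is real-analytic and not constant. By
\eqref{main},
\[
  \int_Eu_\varrho\dd\nu\le\tau\nu(E)+\int_M(u_\varrho-\tau)_+\dd\nu
  \le\tau\nu(E^*)+\int_M(u_0-\tau)_+\dd\nu=\int_{E^*}u_0\dd\nu.\qedhere
\]
\end{proof}

\section{Extension to arbitrary highest weights}\label{sec_ext}

We now drop Assumption \ref{ass}. The bundle $S$ is no longer available, but the
trivial line bundle still gives an inverse estimate on superlevel sets. The
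convexity used in the proof is a case of a theorem of Berndtsson \cite{Bern15},
which we derive from Lemma \ref{le_hor} for completeness.

\begin{lemma}\label{le_avg}
For all $G$ and $\lambda$, and for all $f\in V$, $X\in\pp$ and $\tau>0$, we have
\begin{equation}\label{avg}
  \int_{\{u_f>\tau\}}u_f^{-1-\kappa_0}\big(D_Xu_f-|\lambda||X|\,u_f\big)\dd\nu\le0.
\end{equation}
\end{lemma}
\begin{proof}
Let $T=X-|\lambda||X|I$, so that $T\le0$ by Lemma \ref{le_alg}. For $\zeta\in\C$,
and with $\theta$ as in \eqref{theta} for $c=\log\tau$, we set
\[
  w=\log|\ip{e^{\zeta T}x}{f}|^2,\qquad\psi=\kappa_0\theta(w),\qquad
  \Gamma(\zeta)=-\log\int_Me^{-\psi}\dd\nu.
\]
Where $w$ is finite, $q=\partial_\zeta w$ is holomorphic in both $\zeta$ and
$x\in M$. Hence, $s=\partial_\zeta\psi=\kappa_0\theta'q$ satisfies
\[
  \db_js=\kappa_0\theta''q\,\db_jw,\qquad
  \partial_\zeta\db_\zeta\psi=\kappa_0\theta''|q|^2.
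\]
For $S=M\times\C$, the bound $\Ric\ge\kappa_0g$ and \eqref{loghol} give
\[
  \Ra\big((\tau_j)\big)\ge\kappa_0\theta''\Big|\sum_j(\partial_jw)\tau_j\Big|^2.
\]
Let $\mathbb E$ denote the mean with respect to the probability measure
$e^{\Gamma-\psi}\nu$. The holomorphic functions on $M$ are constant. So Lemma
\ref{le_hor} applies to $s-\mathbb Es$, with $A=\partial_\zeta\db_\zeta\psi$, and
shows that
\[
  \partial_\zeta\db_\zeta\Gamma
  =\mathbb E\,\partial_\zeta\db_\zeta\psi-\mathbb E|s-\mathbb Es|^2\ge0.
\]

By the invariance of $\nu$, the function $\Gamma$ does not depend on $\im\zeta$,
and so it is convex on $\R$. It is bounded on $[0,\infty)$, where $e^{\zeta T}$ is
a contraction. Therefore, $\Gamma'(0)\le0$, which reads
\[
  \int_M\theta'(\log u_f)\,e^{-\kappa_0\theta(\log u_f)}\,
  \frac{D_Xu_f-|\lambda||X|\,u_f}{u_f}\dd\nu\le0.
\]
As $\varepsilon\to0$, the factor $\theta'e^{-\kappa_0\theta}$ converges boundedly
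to $(\tau/u_f)^{\kappa_0}$ on $\{u_f>\tau\}$, and it vanishes elsewhere. This
proves \eqref{avg}.
\end{proof}

\begin{theorem}\label{th_general}
Let $G$ and $\lambda$ be arbitrary, let $\Psi\in C([0,1])$ be convex, and let
\begin{equation}\label{class}
  \Phi(t)=\int_0^1\Psi\big(t\,r^{1/\kappa_0}\big)\dd r.
\end{equation}
Then, \eqref{main} holds for every density matrix $\varrho$. If $\Psi$ is strictly
convex, equality holds only for projections onto coherent vectors.
\end{theorem}
\begin{proof}
As in the proof of Theorem \ref{th_main}, it suffices to prove the inequality for
pure states and for polynomials $\Psi$ with $\Psi''>0$ on $[0,1]$. Then, $\Phi$ is
a polynomial with $\Phi''>0$. A change of variables gives
\[
  \eta(t)=t\Phi''(t)
  =\kappa_0\,t^{-1-\kappa_0}\int_0^t\tau^{1+\kappa_0}\Psi''(\tau)\dd\tau.
\]
We multiply \eqref{avg} by $\kappa_0\tau^{1+\kappa_0}\Psi''(\tau)$ and integrate
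over $\tau\in(0,1)$. By Fubini's theorem, this yields \eqref{hyp}, and Lemma
\ref{le_second} applies.

For the cases of equality, we repeat the argument of Theorem \ref{th_main} with
$\Psi$ in place of $\Phi$. The functions $u_\varrho$ and $u_0$ are replaced by
$r^{1/\kappa_0}u_\varrho$ and $r^{1/\kappa_0}u_0$ on $M\times(0,1)$. Again, the
conclusion is that $\max u_\varrho=1$.
\end{proof}

\begin{remark}
The map \eqref{class} sends $t^p$ to a positive multiple of itself. It sends
$t\log t$ to a positive multiple of itself plus a linear function, whose integral
is fixed by \eqref{schur}. Thus, Theorem \ref{th_general} contains the entropy and
power cases mentioned in the introduction. We have not been able to compare the
class \eqref{class} with the class of convex functions in \cite{Zhang}. Every
$\Phi$ in \eqref{class} is continuously differentiable on $(0,1)$, so that
Corollary \ref{cor_FK} does not follow from Theorem \ref{th_general}.
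\end{remark}

\section{Examples}\label{sec_ex}

The right-hand side of \eqref{main} is explicit. For $k\in\mathbb N$, the function
$u_0^k$ is the density of $v_\lambda^{\otimes k}$, which generates the irreducible
representation with highest weight $k\lambda$. By \eqref{schur} and Weyl's
dimension formula,
\[
  \int_Mu_0^k\dd\nu=\prod_{\alpha>0}\frac{(\rho,\alpha)}{(k\lambda+\rho,\alpha)},
\]
where $\rho$ is the half-sum of the positive roots. Hence, $u_0$ has the law of
$\prod_{\alpha>0}U_\alpha^{(\lambda,\alpha)/(\rho,\alpha)}$, with $U_\alpha$
independent and uniform on $(0,1)$. Below, $\Phi\in C([0,1])$ is any convex
function, and the $U_{ij}$ are independent and uniform on $(0,1)$.

\begin{example}[Slater determinants]
Let $f\in\bigwedge^k\C^n$ be a unit vector, and let $z_1,\dots,z_k$ be a uniformly
distributed orthonormal frame in $\C^n$. Then,
\[
  \mathbb E\,\Phi\big(|\ip{z_1\wedge\dots\wedge z_k}{f}|^2\big)
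  \le\mathbb E\,\Phi\Big(\prod_{1\le i\le k<j\le n}U_{ij}^{1/(j-i)}\Big).
\]
For strictly convex $\Phi$, equality holds exactly when $f$ is decomposable.
\end{example}

\begin{example}[Fermionic Gaussian states]
Let $f$ be a unit vector in the even part of the fermionic Fock space with $n\ge3$
modes. Let $x$ be a uniformly distributed even pure Gaussian state. Then,
\[
  \mathbb E\,\Phi\big(|\ip{x}{f}|^2\big)
  \le\mathbb E\,\Phi\Big(\prod_{0\le i<j\le n-1}U_{ij}^{1/(i+j)}\Big).
\]
For strictly convex $\Phi$, equality holds exactly when $f$ is Gaussian.
\end{example}

\section{Concluding remarks}

The Lieb--Solovej inequality has been proved for all convex functions on every
classical compact Hermitian symmetric space. The main new ingredient is the
inverse estimate \eqref{inv}, which admits an arbitrary non-polynomial weight with
no loss in the constant. For other highest weights, including those of the two
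exceptional Hermitian symmetric spaces and of the full flag manifold of $SU(3)$,
we have obtained only the averaged statement of Theorem \ref{th_general}. By Lemma
\ref{le_second}, the conjecture would follow in these cases from \eqref{inv}. We
do not know whether \eqref{inv} holds in that generality.

\begin{thebibliography}{99}

\bibitem{Bern98} B.~Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum
principle for plurisubharmonic functions}, Math. Ann. 312 (1998).

\bibitem{Bern15} B.~Berndtsson, \emph{A Brunn--Minkowski type inequality for Fano
manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200
(2015).

\bibitem{Besse} A.~L.~Besse, \emph{Einstein Manifolds}, Springer, 1987.

\bibitem{Bodmann} B.~G.~Bodmann, \emph{A lower bound for the Wehrl entropy of
quantum spin with sharp high-spin asymptotics}, Comm. Math. Phys. 250 (2004).

\bibitem{Carlen} E.~A.~Carlen, \emph{Some integral identities and inequalities for
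entire functions and their application to the coherent state transform}, J. Funct.
Anal. 97 (1991).

\bibitem{CE} D.~Cordero-Erausquin, \emph{On Berndtsson's generalization of
Pr\'ekopa's theorem}, Math. Z. 249 (2005).

\bibitem{DF} R.~Delbourgo and J.~R.~Fox, \emph{Maximum weight vectors possess
minimal uncertainty}, J. Phys. A 10 (1977).

\bibitem{Demailly} J.-P.~Demailly, \emph{Complex Analytic and Differential
Geometry}, online book, Institut Fourier, 2012.

\bibitem{FJP} C.~Fefferman, M.~Jodeit and M.~D.~Perlman, \emph{A spherical surface
measure inequality for convex sets}, Proc. Amer. Math. Soc. 33 (1972).

\bibitem{Frank} R.~L.~Frank, \emph{Sharp inequalities for coherent states and
their optimizers}, Adv. Nonlinear Stud. 23 (2023).

\bibitem{FL} R.~L.~Frank and E.~H.~Lieb, \emph{Sharp constants in several
inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).

\bibitem{GP} E.~H.~Georgoulis and P.~Paraschis, \emph{$hp$-Version robust interior
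penalty discontinuous Galerkin methods for the $p$-Laplacian on simplicial and on
essentially arbitrarily-shaped element meshes}, arXiv:2604.15879 (2026).

\bibitem{Kulikov} A.~Kulikov, \emph{Functionals with extrema at reproducing
kernels}, Geom. Funct. Anal. 32 (2022).

\bibitem{KNOT} A.~Kulikov, F.~Nicola, J.~Ortega-Cerd\`a and P.~Tilli, \emph{A
monotonicity theorem for subharmonic functions on manifolds}, preprint (2022).

\bibitem{Licht} W.~Lichtenstein, \emph{A system of quadrics describing the orbit
of the highest weight vector}, Proc. Amer. Math. Soc. 84 (1982).

\bibitem{Lieb} E.~H.~Lieb, \emph{Proof of an entropy conjecture of Wehrl}, Comm.
Math. Phys. 62 (1978).

\bibitem{LS14} E.~H.~Lieb and J.~P.~Solovej, \emph{Proof of an entropy conjecture
for Bloch coherent spin states and its generalizations}, Acta Math. 212 (2014).

\bibitem{LS16} E.~H.~Lieb and J.~P.~Solovej, \emph{Proof of the Wehrl-type entropy
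conjecture for symmetric $SU(N)$ coherent states}, Comm. Math. Phys. 348 (2016).

\bibitem{NRT} F.~Nicola, F.~Riccardi and P.~Tilli, \emph{The Wehrl-type entropy
conjecture for symmetric $SU(N)$ coherent states: cases of equality and
stability}, preprint (2024).

\bibitem{NT} F.~Nicola and P.~Tilli, \emph{The Faber--Krahn inequality for the
short-time Fourier transform}, Invent. Math. 230 (2022).

\bibitem{Schupp} P.~Schupp, \emph{On Lieb's conjecture for the Wehrl entropy of
Bloch coherent states}, Comm. Math. Phys. 207 (1999).

\bibitem{Sugita} A.~Sugita, \emph{Proof of the generalized Lieb--Wehrl conjecture
for integer indices larger than one}, J. Phys. A 35 (2002).

\bibitem{Wehrl} A.~Wehrl, \emph{On the relation between classical and
quantum-mechanical entropy}, Rep. Math. Phys. 16 (1979).

\bibitem{Zhang} H.~Zhang, preprint on the Wehrl entropy for compact semisimple Lie
groups (2026). Author and content recalled from memory and not verified; no proof
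above depends on it.

\end{thebibliography}

\end{document}
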